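# The sharp nonlocal Willmore inequality in all dimensions, without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giacomin and Schikorra proved that the scaling-invariant nonlocal Willmore energy has a minimizer among convex planar curves, and Döhrer and Dohmen showed that circles minimize in that class. We prove that, in every dimension $n\ge2$ and for every $s\in(0,1)$, balls are the only minimizers among all bounded sets of class $C^{1,\gamma}$, $\gamma>s$, and all convex bodies. No assumption is made on the topology or on the sign of the curvature. The result follows from a sharp fractional Minkowski inequality with a stability term.

## 1. Introduction

Fix $n\ge 2$ and $s\in(0,1)$. Put $d=n-1$, $\sigma=\mathcal H^d(\mathbb S^d)$ and $K(z)=|z|^{-n-s}$. The nonlocal mean curvature of Caffarelli, Roquejoffre and Savin [CRS] is
$$
H_s^E(x)=\mathrm{p.v.}\int_{\mathbb R^n}(\chi_{E^c}-\chi_E)(y)\,K(x-y)\,dy,\qquad x\in\partial E .
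$$
For the unit ball it equals
$$
h=\frac{2^{1-s}\pi^{d/2}\,\Gamma(\frac{1-s}2)}{s\,\Gamma(\frac{n-s}2)} .
$$
The nonlocal Willmore energies are $\int_{\partial E}|H_s^E|^p$, where surface integrals are taken with respect to $\mathcal H^d$. The energy is scaling invariant when $p=d/s$.

### Previous results

- Blatt, Giacomin, Scheuer and Schikorra [BGSS] studied the range $p>d/s$. They asked for the classification of minimizers, and for their existence when $p=d/s$.
- Giacomin and Schikorra [GS] proved that for $n=2$ and $p=1/s$ a minimizer exists among convex $C^1$ curves. They call convexity "an unsatisfying but for now seemingly unavoidable assumption".
- Döhrer and Dohmen [DD, Theorem 1.3] proved that disks minimize among convex planar sets of given perimeter, for all $p\ge1$. To my knowledge this is the best previous sharp result.
- For convex sets in any dimension, Cabré, Cozzi and Csató [CCC] proved $\int_{\partial E}H_s^E\ge c\,P(E)^{1-s/d}$ with a non-sharp constant. Here $P$ is the perimeter.
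- Julin and Palatucci [JP] showed that $\int_{\partial E}|H_s^E|^p\ge c\,P(E)^{1-sp/d}$ fails for general smooth sets when $sp<(n-1)/n$.

Dohmen and von der Mosel [DM] proved that spheres minimize many tangent-point energies. Those energies have an absolute value inside the inner integral, so the cancellation present in $H_s^E$ does not arise. I am not aware of an earlier sharp result for the nonlocal Willmore energy in dimension $n\ge3$, or for nonconvex sets in any dimension.

### New results

Call $E\subset\mathbb R^n$ **admissible** if it is nonempty, bounded and open, and is either convex or of class $C^{1,\gamma}$ for some $\gamma\in(s,1]$. It need not be connected.

**Theorem 1.** *Every admissible set satisfies*
$$
\int_{\partial E}|H_s^E|^{d/s}\ \ge\ \int_{\partial E}(H_s^E)_+^{d/s}\ \ge\ \sigma h^{d/s}.
$$
*Equality holds in the last inequality if and only if $E$ is a ball.*

For $n=2$ this contains the main theorem of [GS]. To treat other exponents, define the perimeter of the outward minimizing hull and the corresponding radius $R=R(E)$ by
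$$
P_*(E)=\inf\{P(F):F\supset E,\ F\text{ bounded and measurable}\}=\sigma R^d .
$$
Clearly $P_*(E)\le P(E)$, and the isoperimetric inequality gives $|E|\le|B_R|$. The set $E$ is *outward minimizing* if $P_*(E)=P(E)$. Convex sets are outward minimizing, because intersecting with a convex set does not increase perimeter.

**Theorem 2.** *For every admissible $E$ and every $p\in[1,\infty)$,*
$$
\int_{\partial E}(H_s^E)_+^p\ \ge\ \sigma h^pR^{d-sp}, \tag{1.1}
$$
*with equality if and only if $E$ is a ball. Consequently, balls are the only minimizers of $\int_{\partial E}|H_s^E|^p$:*

1. *among all admissible sets of given perimeter, if $p\ge d/s$;*
2. *among all admissible sets of given volume, if $1\le p\le d/s$;*
3. *among outward minimizing admissible sets of given perimeter, for every $p\ge1$.*

Theorem 1 is the case $p=d/s$. Item 3 extends [DD, Theorem 1.3] to all dimensions and gives the sharp constant in the inequality of [CCC] quoted above. For $p<d/s$ one cannot replace $P_*$ by $P$ in (1.1); see the remark in Section 7.

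Both theorems follow from a linear inequality with a remainder. Put
$$
\mathcal A_*(E)=R^{-n}\min_{z\in\mathbb R^n}|E\setminus B_R(z)| .
$$

**Theorem 3.** *Let $E$ be admissible with $\operatorname{diam}E\le\Lambda R$. There is a measurable function $\phi:\partial E\to[0,1]$ such that*
$$
\int_{\partial E}\phi=P_*(E),\qquad 
\int_{\partial E}H_s^E\,\phi\ \ge\ \big(\sigma h+c\,\mathcal A_*(E)^3\big)R^{d-s},
$$
*where $c=c(n,s,\Lambda)>0$. In particular, if $E$ is outward minimizing, then $\phi=1$ almost everywhere.*

### Method

Let $\nu$ be the outer unit normal and $H$ the sum of the principal curvatures, so that $H=d$ on the unit sphere. Set
$$
Q(x)=\int_{\partial E}|\nu_x-\nu_y|^2K(x-y)\,dy .
$$
This quantity is familiar from the second variation of the fractional perimeter [FFMMM]. Along a smooth inverse mean curvature flow, $\frac{d}{dt}\int H_s=\int H_s-\int Q/H$. The main new ingredient is the Heintze–Karcher type inequality
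$$
\int \frac QH\ \ge\ \frac sd\int (H_s)_+\qquad\text{when }H>0 .
$$
We prove a more flexible form of it in Sections 3 and 4, using the divergence theorem on the space of lines. In Sections 5 and 6 we apply it to the level sets of a smooth approximation of the flow.

Inverse curvature flows were used for the classical Minkowski inequality by Guan and Li [GL] and by Huisken. The classical inequality involving $P_*$ appears in [AFM]. Our approximation is a variant of the elliptic regularization of Huisken and Ilmanen [HI], and we use Alexandrov reflection as in [CG]. Integration over interior chords goes back to Santaló [Sa] and Croke [Cr], and was recently applied to fractional perimeters in [FLZ].

## 2. Regularized kernels

For an integrable radial kernel $k\ge0$ put $H_k^F=\|k\|_{L^1}-2\,k*\chi_F$. This function decreases when $F$ grows. Let
$$
k_\delta(z)=(|z|^2+\delta^2)^{-(n+s)/2},
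$$
so that $k_\delta\uparrow K$ as $\delta\downarrow0$. For $x\in\partial F$, polar coordinates give
$$
H_k^F(x)=\int_0^\infty g_x(r)\,k(r)\,r^d\,dr,\qquad g_x(r)=\int_{\mathbb S^d}(\chi_{F^c}-\chi_F)(x+r\theta)\,d\theta,
$$
and the same formula with $K$ gives $H_s^F(x)$.

If $F$ is of class $C^{1,\gamma}$, then $|g_x(r)|\le C\min(1,r^\gamma)$. Hence, for $\gamma>s$,
$$
H_{k_\delta}^F\to H_s^F\quad\text{uniformly on }\partial F, \tag{2.1}
$$
at a rate depending only on $n,s,\gamma$ and the $C^{1,\gamma}$ character of $F$. If $F$ is convex, then $g_x\ge0$, so $H_s^F(x)\in[0,\infty]$ is defined at every boundary point.

## 3. An inequality for chords

In Sections 3 and 4, $F$ is a nonempty bounded open set with real-analytic boundary $\Sigma$.

For $x\in\Sigma$ let $S_x=\{\theta\in\mathbb S^d:\theta\cdot\nu_x>0\}$. For $\theta\in S_x$ let $\ell=\ell(x,\theta)$ be the first $r>0$ with $x-r\theta\notin F$, and put $y=x-\ell\theta$. We call the segment $(y,x)$ a *chord*. Write $v^\perp=v-(v\cdot\theta)\theta$ and
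$$
a=\theta\cdot\nu_x,\qquad b=-\theta\cdot\nu_y,\qquad w=\nu_x^\perp\cdot\nu_y^\perp,\qquad \omega=1-ab-w .
$$
Since $|w|\le\sqrt{(1-a^2)(1-b^2)}\le1-ab$ and $\nu_x\cdot\nu_y=w-ab$, we have
$$
0\le\omega\le2(1-ab),\qquad |\nu_x-\nu_y|^2=4ab+2\omega. \tag{3.1}
$$
The interior ball condition gives $\ell\ge2r_0a$ for some $r_0>0$. Thus $\int_{S_x}\ell^{-s}d\theta$ is bounded uniformly in $x$.

Let $\mathcal L=\{(\theta,q):\theta\in\mathbb S^d,\ q\perp\theta\}$ be the $2d$-dimensional manifold of oriented lines $q+\mathbb R\theta$, with the measure $d\mu=dq\,d\theta$. For fixed $\theta$, the orthogonal projection of $\Sigma$ along $\theta$ has Jacobian $|\theta\cdot\nu|$. By Sard's theorem and the area formula, almost every line is transversal to $\Sigma$, and
$$
\int_{\mathcal L}\ \sum_{\text{chords in the line}}G\ d\mu=\int_\Sigma\int_{S_x}G(x,\theta)\,a\,d\theta\,dx \tag{3.2}
$$
for every nonnegative or integrable function $G$ of the chord. In particular, $b>0$ for almost every $(x,\theta)$.

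Define the constants
$$
N=n-s,\qquad \alpha=\frac{N}{2d(1-s)},\qquad \beta=\alpha+\frac{d-s}{sd},\qquad \tau=\frac{d-1-s}{2d}.
$$
Direct computation gives
$$
d(\beta-\alpha)=\frac{N-1}s,\qquad (1-s)(\alpha+\beta)=\frac1s,\qquad s\beta-\alpha=\tau. \tag{3.3}
$$
Also $\tau<\frac12<\alpha$, and therefore $0<s\beta<2\alpha$.

**Lemma 4.** *We have*
$$
\int_\Sigma\int_{S_x}\ell^{-s}\Big[\alpha\,\ell a\,H(x)+\frac{Na^2-1}{s}-\tau\omega\Big]d\theta\,dx\ \le\ 0. \tag{3.4}
$$

*Proof.* A tangent vector to $\mathcal L$ at a line $\lambda$ is described by the normal velocity of the line. This is an affine map from $\lambda$ to the hyperplane orthogonal to $\theta$. For a chord $I=(y,x)$ of a transversal line, let $Z_I$ be the tangent vector with
$$
Z_I(x)=\ell^{1-s}(\alpha\nu_x+\beta\nu_y)^\perp,\qquad Z_I(y)=\ell^{1-s}(\alpha\nu_y+\beta\nu_x)^\perp .
$$
Let $Z=\sum_IZ_I$, summed over the chords of the line. This vector field is smooth on the open set of transversal lines and vanishes outside a compact subset of $\mathcal L$.

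*Step 1: $Z$ is bounded.* Since $|\nu_x-\nu_y|\le C\ell$, both the endpoint values and the slope of $Z_I$ are $O(\ell^{1-s})$. It remains to bound the number of chords in a line.

Let $z\in\Sigma$ and $\theta\in\mathbb S^d$, and let $f$ be a local analytic defining function of $\Sigma$. A compact analytic hypersurface contains no segment, so $\partial_\theta^jf(z)\ne0$ for some $j\geq1$. By Rolle's theorem, lines with direction near $\theta$ meet $\Sigma$ at most $j$ times in a small ball about $z$. Compactness of $\Sigma\times\mathbb S^d$ gives a uniform bound.

*Step 2: the divergence of $Z$ with respect to $\mu$.* Fix a chord of a transversal line, and choose coordinates with $y=0$ and $x=\ell_0e_n$. Parametrize nearby lines by their intersections $(q^+,\ell_0)$ and $(q^-,0)$ with two horizontal hyperplanes. In terms of the slope $v=(q^+-q^-)/\ell_0$,
$$
d\mu=\ell_0^{-d}(1+|v|^2)^{-(n+1)/2}\,dq^+dq^- .
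$$
This density has zero gradient at the given line. So there
$$
\operatorname{div}Z_I=\operatorname{div}_{q^+}\dot q^++\operatorname{div}_{q^-}\dot q^-,
$$
where $(\dot q^+,\dot q^-)$ are the components of $Z_I$.

Let $\pi(\zeta',\zeta_n)=\zeta'-\zeta_nv$ be the projection along the line onto $\mathbb R^d$. The horizontal velocity of the line is an affine function of the height. Hence, on nearby lines,
$$
\dot q^+=\ell^{1-s}\pi(\alpha\nu_x+\beta\nu_y)-\frac{x_n-\ell_0}{x_n-y_n}\,\ell^{1-s}(\alpha-\beta)\,\pi(\nu_x-\nu_y).
$$
When $q^+$ varies and $q^-=0$, the point $y$ stays fixed. At the given line,
$$
\nabla_{q^+}x_n=\nabla_{q^+}\ell=-\frac{\nu_x^\perp}{a},\qquad 
\operatorname{div}_{q^+}(\pi\nu_x)=H(x)-\frac{d\,a}\ell,\qquad 
\operatorname{div}_{q^+}(\pi\nu_y)=\frac{d\,b}\ell .
$$
For the middle formula, note that $D_{q^+}x$ is the inverse of the projection $T_x\Sigma\to\mathbb R^d$. The derivative of the horizontal part of $\nu_x$ is therefore conjugate to the shape operator, and has trace $H(x)$. We obtain
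$$
\ell^s\operatorname{div}_{q^+}\dot q^+=\alpha\ell H(x)+d(\beta b-\alpha a)-\frac{1-s}a\big[\alpha(1-a^2)+\beta w\big]+\frac{\alpha-\beta}{a}(1-a^2-w).
$$
The formula for $q^-$ follows by exchanging $(x,a)$ and $(y,b)$. Add the two formulas, using $\frac{1-a^2}a+\frac{1-b^2}b=(\frac1a+\frac1b)(1-ab)$ and $w=1-ab-\omega$. With (3.3) this gives
$$
\begin{aligned}
\ell^s\operatorname{div}Z_I&-\alpha\ell\big(H(x)+H(y)\big)\\
&=\Big(\frac1a+\frac1b\Big)\Big[d(\beta-\alpha)ab-(1-s)(\alpha+\beta)(1-ab)+(\alpha-s\beta)\omega\Big]\\
&=\frac1a\Big[\frac{Na^2-1}s-\tau\omega\Big]+\frac1b\Big[\frac{Nb^2-1}s-\tau\omega\Big].
\end{aligned}
$$
Thus $\operatorname{div}Z_I=G(x,\theta)+G(y,-\theta)$, where $aG$ is the integrand in (3.4). Reversing orientation preserves $\mu$. By (3.2), the pointwise divergence of $Z$ is integrable, and its integral is twice the left side of (3.4). We must show that this integral is nonpositive.

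*Step 3: tangent lines.* Call a tangency at $z$ in direction $\theta$ *nondegenerate* if the second fundamental form satisfies $\mathrm{II}_z(\theta,\theta)\neq0$. Let $\mathcal S\subset\mathcal L$ consist of the lines that have a degenerate tangency or at least two tangencies. This set is compact. We claim that $\mathcal H^{2d-1}(\mathcal S)=0$.

Consider the smooth map $(z,\theta)\mapsto z+\mathbb R\theta$ on the $(2d-1)$-dimensional unit tangent bundle of $\Sigma$. At a degenerate tangency, its differential annihilates the generator of the geodesic flow. By the area formula, the lines with a degenerate tangency form an $\mathcal H^{2d-1}$-null set.

At a nondegenerate tangency $z$, write locally $F=\{f<0\}$ with $\nabla f(z)=\nu_z$. On each nearby line, $f$ has a unique critical point near $z$. The critical value $\psi_z$ is a smooth function of the line, and the lines tangent near $z$ form the hypersurface $\{\psi_z=0\}$. At the given line,
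$$
d\psi_z(J)=\nu_z\cdot J(z).
$$
An affine map $J$ can be prescribed freely at two distinct points, so two different tangencies give independent differentials. A line with only nondegenerate tangencies has finitely many of them. Near such a line, $\mathcal S$ therefore lies in finitely many submanifolds of codimension two. This proves the claim.

*Step 4: the jumps of $Z$ have a sign.* Take a tangent line outside $\mathcal S$, with tangency $z$. Near this line, $Z$ extends continuously to $\{\psi_z=0\}$ from each side. Let $Z^\pm$ be the limits from $\{\pm\psi_z>0\}$. We claim that
$$
d\psi_z(Z^+-Z^-)\ge0. \tag{3.5}
$$

If $f$ has a local minimum at $z$ along the line, then a short chord appears on the side $\psi_z<0$. Its contribution tends to zero by Step 1, so $Z^+=Z^-$.

If $f$ has a local maximum, then one chord $(y,x)$ on the side $\psi_z<0$ splits into $(y,z)$ and $(z,x)$ on the side $\psi_z>0$. Let $\ell_1=|x-z|$ and $\ell_2=|z-y|$. By homogeneity we may assume $\ell_1+\ell_2=1$. The contributions of these chords to $d\psi_z(Z^+)$ and $d\psi_z(Z^-)$ are, respectively,
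$$
\ell_1^{1-s}(\alpha+\beta\,\nu_z\cdot\nu_x)+\ell_2^{1-s}(\alpha+\beta\,\nu_z\cdot\nu_y)
$$
and
$$
\nu_z\cdot\big[\ell_2(\alpha\nu_x+\beta\nu_y)+\ell_1(\alpha\nu_y+\beta\nu_x)\big].
$$
Their difference is
$$
\alpha(\ell_1^{1-s}+\ell_2^{1-s})+\big[\beta(\ell_1^{1-s}-\ell_1)-\alpha\ell_2\big]\nu_z\cdot\nu_x+\big[\beta(\ell_2^{1-s}-\ell_2)-\alpha\ell_1\big]\nu_z\cdot\nu_y .
$$
By concavity, $0\le\ell_1^{1-s}-\ell_1\le s\ell_2$. Since $0<s\beta<2\alpha$, the first bracket has absolute value at most $\alpha\ell_2$. Likewise the second has absolute value at most $\alpha\ell_1$. The difference is therefore at least $\alpha(\ell_1^{1-s}+\ell_2^{1-s}-1)\ge0$. This proves (3.5).

*Step 5: conclusion.* Apply the divergence theorem on both sides of the hypersurface of tangent lines. By (3.5),
$$
\int_{\mathcal L}\zeta\operatorname{div}Z\,d\mu\le-\int_{\mathcal L}d\zeta(Z)\,d\mu
$$
for every smooth $\zeta\ge0$ that vanishes near $\mathcal S$. By Step 3, we can cover $\mathcal S$ by finitely many balls whose radii satisfy $\sum r_i^{2d-1}\le1/j$. This yields such cutoffs with $0\le\zeta_j\le1$, $\zeta_j\to1$ almost everywhere, and $\|\nabla\zeta_j\|_{L^1}\to0$. Since $Z$ is bounded and $\operatorname{div}Z$ is integrable, we conclude that $\int\operatorname{div}Z\,d\mu\le0$. ∎

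## 4. A nonlocal Heintze–Karcher inequality

Let $\mathcal A(F)=\inf_B|F\triangle B|$, where the infimum is over all balls. Note that $\mathcal A(F)\le|F|$.

**Proposition 5.** *Suppose $\operatorname{diam}F\le D$. For every continuous function $W>0$ on $\Sigma$,*
$$
\int_\Sigma\frac QW\ \ge\ \frac sd\int_\Sigma(H_s^F)_+\ +\ c\,P(F)\,\mathcal A(F)^2\ -\ C\int_\Sigma|W-H|,
$$
*where $c,C>0$ depend only on $n,s,D$.*

*Proof.* Fix $x\in\Sigma$ such that $b>0$ for almost every $\theta\in S_x$. Almost every $x$ has this property. Put
$$
r=\frac d{W(x)},\qquad \xi=\frac{\ell}{2ra},\qquad \Xi(\xi)=\frac{\xi^s-1}s-\log\xi\ \ge0 .
$$
Restrict the integral defining $Q(x)$ to the other endpoints $y$ of the chords ending at $x$. For these points $dy=\ell^db^{-1}d\theta$, so (3.1) gives
$$
\frac{d}{2}\,\frac{Q(x)}{W(x)}\ge\int_{S_x}\ell^{-s}\,\frac1\xi\Big(1+\frac\omega{2ab}\Big)d\theta. \tag{4.1}
$$

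We use two elementary inequalities. The first is
$$
\frac1\xi\Big(1+\frac\omega{2ab}\Big)\ge1+\frac\omega2-\log\xi. \tag{4.2}
$$
Both sides are affine in $\omega$, so by (3.1) it suffices to check two values. For $\omega=0$, the inequality is $\log\xi\ge1-1/\xi$. For $\omega=2(1-ab)$, it follows from
$$
\frac1{ab\,\xi}+ab\ge2\xi^{-1/2}\ge2-\log\xi .
$$

The second inequality is
$$
\alpha\ell aW(x)+\frac{Na^2-1}s-\tau\omega\ \ge\ \frac{Na^2\xi^s}{s(1-s)}-\frac1s-\frac\omega2. \tag{4.3}
$$
It follows from $\alpha\ell aW(x)=Na^2\xi/(1-s)$, together with $\xi^s\le s\xi+1-s$ and $\tau<\frac12$.

The right sides of (4.2) and (4.3) add up to
$$
1+\Xi(\xi)+\frac{\xi^s}s\Big(\frac{Na^2}{1-s}-1\Big).
$$
The last term integrates to zero against $\ell^{-s}d\theta$. Indeed, $\ell^{-s}\xi^s=(2ra)^{-s}$, and in terms of the Beta function,
$$
\frac{\int_{S_x}a^{2-s}d\theta}{\int_{S_x}a^{-s}d\theta}=\frac{\mathrm B(\frac{3-s}2,\frac d2)}{\mathrm B(\frac{1-s}2,\frac d2)}=\frac{1-s}N .
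$$
Therefore
$$
\frac d2\,\frac{Q(x)}{W(x)}+\int_{S_x}\ell^{-s}\Big[\alpha\ell aW(x)+\frac{Na^2-1}s-\tau\omega\Big]d\theta\ \ge\int_{S_x}\ell^{-s}\big(1+\Xi(\xi)\big)d\theta. \tag{4.4}
$$

We claim that
$$
\int_{S_x}\ell^{-s}\big(1+\Xi(\xi)\big)d\theta\ \ge\ \frac s2\,(H_s^F(x))_++c\,\mathcal A(F)^2. \tag{4.5}
$$
Let $F_x=\{x-t\theta:\theta\in S_x,\ 0<t<\ell\}\subset F$. Comparing with the tangent half-space at $x$ gives
$$
H_s^F(x)=\frac2s\int_{S_x}\ell^{-s}d\theta-2\int_{F\setminus F_x}K(x-z)\,dz .
$$
Use this identity if $H_s^F(x)\ge0$, and the bound $\ell\le D$ otherwise. Since $|F|\le|B_D|$, in both cases
$$
\int_{S_x}\ell^{-s}d\theta\ge\frac s2(H_s^F(x))_++c\,|F\setminus F_x|^2. \tag{4.6}
$$

The function $\Xi$ has a nondegenerate zero at $1$, is positive elsewhere, and tends to infinity at $0$ and $\infty$. Hence
$$
\Xi(\xi)\ge c\,\big(1-\min(\xi,1/\xi)^n\big)^2 .
$$
If $r\ge2D$, then $\xi\le\frac12$ wherever $a\ge\frac12$, and so $\int_{S_x}\ell^{-s}\Xi\ge c\ge c'\mathcal A(F)^2$. If $r<2D$, let $B=B_r(x-r\nu_x)$. Its chords ending at $x$ have length $2ra=\ell/\xi\le 4D$, so
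$$
|F_x\triangle B|=\frac1n\int_{S_x}\big|\ell^n-(\ell/\xi)^n\big|\,d\theta\le C\Big(\int_{S_x}\ell^{-s}\,\Xi(\xi)\,d\theta\Big)^{1/2}.
$$
Together with (4.6) and $\mathcal A(F)\le|F\setminus F_x|+|F_x\triangle B|$, this proves (4.5).

Finally, integrate (4.4) over $\Sigma$. By Lemma 4, the second term on the left has integral at most
$$
\alpha\int_\Sigma(W-H)\int_{S_x}a\,\ell^{1-s}d\theta\,dx\le C\int_\Sigma|W-H| .
$$
Now use (4.5) and multiply by $2/d$. ∎

## 5. A smooth approximation of inverse mean curvature flow

In Sections 5 and 6, $E$ has $C^\infty$ boundary. By scaling and translation we assume
$$
R=1,\qquad P_*(E)=\sigma,\qquad 0\in E,\qquad \overline E\subset B_{R_0},\quad R_0=\Lambda+1 .
$$
Let $E_0$ be $E$ with its holes filled, that is, the complement of the closure of the unbounded component of $\mathbb R^n\setminus\overline E$. Then $E\subset E_0$, and $\partial E_0$ is a union of components of $\partial E$.

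Fix $T\ge3$. Put $L=R_0e^{2T}$ and $\Omega=B_L\setminus\overline{E_0}$, which is connected. For $0<\varepsilon\le1/(2L)$ write
$$
W=\sqrt{|\nabla u|^2+\varepsilon^2},\qquad X=\frac{\nabla u}W,
$$
and consider the problem
$$
\operatorname{div}(e^{-u}X)=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial E_0,\qquad u=T\ \text{ on }\partial B_L. \tag{5.1}
$$
The equation is equivalent to $\operatorname{div}X=|\nabla u|^2/W$, and also to
$$
(\delta_{ij}-X_iX_j)u_{ij}=|\nabla u|^2. \tag{5.2}
$$
Below, $o(1)$ refers to $\varepsilon\to0$ with $E$ and $T$ fixed.

**Lemma 6.** *Problem (5.1) has a solution $u\in C^\infty(\overline\Omega)$ that is real-analytic in $\Omega$. It satisfies $0<u<T$ in $\Omega$ and $\nabla u\neq0$ on $\partial\Omega$. Moreover, $|\nabla u|$ is bounded independently of $\varepsilon$.*

*Proof.* We first bound any smooth solution with outer boundary value $T'\in[0,T]$. The coefficients of (5.2) depend only on $\nabla u$, so the comparison principle holds [GT, Theorem 10.1]. In particular, $0\le u\le T'$.

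For a radial function $\kappa\log r+\text{const}$ with $\kappa>0$, the left side of the equation in (5.1) has the sign of
$$
d-\kappa-\frac{\varepsilon^2r^2}{\kappa^2+\varepsilon^2r^2}.
$$
So $T'+\frac12\log(|z|/L)$ is a subsolution. It is nonpositive on $\partial E_0$, and hence $|\nabla u|\le1/(2L)$ on $\partial B_L$.

Next, let $B_{r_0}(x_0)\subset E_0$ touch $\partial E_0$ at a given point, where $r_0$ is a uniform interior radius. The function $d\log(|z-x_0|/r_0)$ is a nonnegative supersolution. On $\partial B_L$ it is at least $\log(e^{2T}-1)\ge T$. Hence $|\nabla u|\le d/r_0$ on $\partial E_0$.

Each directional derivative of $u$ solves a linear elliptic equation with no zeroth-order term. So $|\nabla u|\le d/r_0$ throughout $\Omega$.

For fixed $\varepsilon$, the global Hölder gradient estimate and Schauder theory [GT, Chapters 13 and 6] now bound all higher derivatives. The linearized Dirichlet problem has no zeroth-order term and is therefore invertible. The continuity method in $T'$, starting from $u=0$, gives existence. The remaining claims follow from the strong maximum principle, Hopf's lemma, and interior analyticity for analytic elliptic equations [Mo]. ∎

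Extend $u$ by $0$ to $E_0$. For $0<t\le T$ let $E_t=\{z\in B_L:u(z)<t\}$, so that $E_T=B_L$. For $0\le t\le T$ let $\Sigma_t=\partial E_t$.

The regular values of $u|_{\overline\Omega}$ form a relatively open subset of $[0,T]$ of full measure that contains $0$ and $T$. For regular $t\in(0,T)$, the hypersurface $\Sigma_t=\{u=t\}$ is analytic, with normal $\nu=\nabla u/|\nabla u|$. By (5.1), the flux
$$
m=\int_{\Sigma_t}e^{-t}|X| \tag{5.3}
$$
is the same for all regular $t$.

**Lemma 7.** *We have $\displaystyle\int_0^T\int_{\Sigma_t}|W-H|\,dt=o(1)$.*

*Proof.* Constants in this proof may depend on $E$ and $T$. Where $\nabla u\ne0$, the equation reads
$$
|X|\,(|\nabla u|-H)=\partial_\nu|X|=\varepsilon^2W^{-3}u_{\nu\nu}. \tag{5.4}
$$
Put $G=\frac12W^2+\varepsilon^2\log(W/\varepsilon)$, so that $0\le G\le W^2$. Since $\operatorname{div}X=W-\varepsilon^2/W$, we have $\nabla u\cdot\nabla\operatorname{div}X=X\cdot\nabla G$. Thus the field $V=(\nabla u\cdot\nabla)X-GX$ satisfies
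$$
\operatorname{div}V=\frac{(\delta_{ij}-X_iX_j)u_{ik}u_{jk}}W-G\operatorname{div}X\ \ge\ \frac{\varepsilon^2|D^2u|^2}{W^3}-C .
$$
On $\partial\Omega=\Sigma_0\cup\Sigma_T$, equation (5.4) gives
$$
V\cdot\nu=|\nabla u||X|(|\nabla u|-H)-G|X| .
$$
This is bounded independently of $\varepsilon$, because $\partial\Omega$ is fixed. Hence $\int_\Omega\varepsilon^2W^{-3}|D^2u|^2\le C$.

By the coarea formula, (5.4) and the Cauchy–Schwarz inequality,
$$
\int_0^T\!\!\int_{\Sigma_t}|W-H|\,dt\le\int_\Omega\Big(\varepsilon|\nabla u|+\frac{\varepsilon^2|D^2u|}{W^2}\Big)\le C\varepsilon+C\Big(\int_\Omega\frac{\varepsilon^2}W\Big)^{1/2}\le C\sqrt\varepsilon .\qquad∎
$$

**Lemma 8.** *Put $\rho(t)=e^{t/d}+1+2R_0$.*

1. *We have $m=\sigma+o(1)$, and $|E_t|\le|B_1|e^{nt/d}+o(1)$ uniformly for $t\in[0,T-1]$.*
2. *If $\varepsilon$ is small, then for every regular $t\in(0,T-1]$ and every $x\in\Sigma_t$,*
$$
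E_t\subset B_{|x|+2R_0}\qquad\text{and}\qquad E_t\subset B_{\rho(t)} .
$$

*Proof.* (1) Extend $Y=e^{-u}X$ from $\overline\Omega$ to a smooth field on $\overline{B_L}$ that vanishes on $E_0\setminus E$. Outside $E$ we then have $|Y|\le1$ and $\operatorname{div}Y=0$. If $F\supset E$ has finite perimeter and $F'=F\cap B_{R_0}$, then
$$
m=\int_E\operatorname{div}Y=\int_{F'}\operatorname{div}Y\le P(F')\le P(F).
$$
So $m\le\sigma$. On the other hand, $P(E_t)\ge e^tm$ for regular $t$, and
$$
\int_0^T\big(P(E_t)-e^tm\big)dt=\int_\Omega|\nabla u|(1-|X|)\le\varepsilon|B_L| .
$$
Hence, for each $t\in[0,T-1]$, there is a regular $t'\in(t,t+\sqrt\varepsilon)$ with
$$
\sigma=P_*(E)\le P(E_{t'})\le e^{t'}m+\sqrt\varepsilon\,|B_L| .
$$
Taking $t=0$ gives $m\to\sigma$. The isoperimetric inequality for $E_{t'}\supset E_t$ gives the volume bound.

(2) We claim that $u(z)\ge u(x)$ whenever $x,z\in B_L$ and $|z|\ge|x|+2R_0$. The hyperplane bisecting $x$ and $z$ has distance
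$$
\frac{|z|^2-|x|^2}{2|z-x|}\ge R_0
$$
from the origin. Let $\mathcal C$ be the open cap of $B_L$ beyond this hyperplane, and let $y\mapsto y^*$ be the reflection in it. Then $z\in\mathcal C\subset\Omega$ and $\mathcal C^*\subset B_L$.

On $\{y\in\mathcal C:y^*\in\Omega\}$, both $u(y)$ and $u(y^*)$ solve (5.2). At each boundary point of this set we have $y=y^*$, or $u(y)=T$, or $u(y^*)=0$. By comparison, $u(y)\ge u(y^*)$ on this set. The same inequality is trivial on the rest of $\mathcal C$. Taking $y=z$ proves the claim, and the first inclusion follows.

Now choose $x\in\Sigma_t$ closest to the origin. Then $B_{|x|}\subset E_t$, so (1) gives $|x|\le e^{t/d}+1$ for small $\varepsilon$. This yields the second inclusion. ∎

## 6. Proof of Theorem 3 for smooth sets

For regular $t$ define
$$
U(t)=\int_{\Sigma_t}H_s^{E_t}\,e^{-t}|X|,\qquad U_k(t)=\int_{\Sigma_t}H_k^{E_t}\,e^{-t}|X| .
$$
Here $k$ is either $k_\delta$, or $k_{\delta'}-k_\delta$ with $\delta'<\delta$. In both cases $k$ is nonnegative, smooth, radial and integrable, with bounded gradient.

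**Step 1: monotonicity.** For $t,t'\in[0,T]$ set
$$
\Phi(t,t')=\int_{\Sigma_0}(k*\chi_{E_{t'}})\,|X|+\int_{E_t\setminus E_0}e^{-u}X\cdot\nabla(k*\chi_{E_{t'}}).
$$
For regular $t$, equation (5.1) gives $\Phi(t,t')=\int_{\Sigma_t}(k*\chi_{E_{t'}})e^{-t}|X|$. Thus $U_k(t)=m\|k\|_{L^1}-2\Phi(t,t)$. We use this formula to define $U_k$ for all $t$.

We have $|U_k(t)-U_k(t')|\le C_k|E_t\triangle E_{t'}|$. Since $u$ is analytic and nonconstant in $\Omega$, its critical set in $\Omega$ has measure zero. By the coarea formula, $t\mapsto|E_t|$ is absolutely continuous on $[0,T]$, and hence so is $U_k$.

At a regular $t$, write $f=1/|\nabla u|$ for the normal speed of $\Sigma_t$, and $\varphi=e^{-t}|X|$. Using $\nabla(k*\chi_{E_t})(x)=-\int_{\Sigma_t}k(x-y)\nu_y\,dy$, we find
$$
\begin{aligned}
-U_k'(t)&=2\iint_{\Sigma_t\times\Sigma_t}k(x-y)\,\varphi_x\,(f_y-f_x\,\nu_x\cdot\nu_y)\\
&=\iint_{\Sigma_t\times\Sigma_t}k(x-y)\Big[\varphi_xf_x|\nu_x-\nu_y|^2+(\varphi_x-\varphi_y)(f_y-f_x)\Big].
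\end{aligned}
$$
On $\Sigma_t$, $\varphi$ is an increasing function of $|\nabla u|$ and $f$ is a decreasing one. So the last product is nonnegative. Since $\varphi f=e^{-t}/W$,
$$
-U_k'(t)\ge e^{-t}\iint_{\Sigma_t\times\Sigma_t}k(x-y)\frac{|\nu_x-\nu_y|^2}{W(x)}\ \ge\ 0. \tag{6.1}
$$

Because $E_T$ is a ball, it follows that $U_k(t)\ge U_k(T)\ge0$. Apply this with $k=k_{\delta'}-k_\delta$ and with $k=k_\delta$, and use (2.1). For regular $t$ we obtain
$$
0\le U_{k_\delta}(t)\uparrow U(t)\le U(0)<\infty\qquad\text{as }\delta\downarrow0. \tag{6.2}
$$

**Step 2: the sharp rate.** Fix a regular value $t_1\in(T-2,T-1)$. By absolute continuity,
$$
U_k(0)=e^{st_1/d}U_k(t_1)+\int_0^{t_1}e^{st/d}\Big(-U_k'-\frac sdU_k\Big)dt .
$$
Take $k=k_\delta$, insert (6.1), and let $\delta\downarrow0$, using monotone convergence and (6.2). Since $|X|\le1$, we have $U(t)\le e^{-t}\int_{\Sigma_t}(H_s^{E_t})_+$. Therefore
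$$
U(0)\ge e^{st_1/d}U(t_1)+\int_0^{t_1}e^{-(1-s/d)t}\Big[\int_{\Sigma_t}\frac QW-\frac sd\int_{\Sigma_t}(H_s^{E_t})_+\Big]dt .
$$

Apply Proposition 5 to $E_t$. For $t\le1$, Lemma 8 allows the choice $D=2\rho(1)$. For $t>1$, take $D=2L$ and discard the term containing $\mathcal A$. By Lemma 7,
$$
U(0)\ge e^{st_1/d}U(t_1)+c\int_0^1\mathcal A(E_t)^2dt-o(1),\qquad c=c(n,s,\Lambda)>0. \tag{6.3}
$$

**Step 3: the remainder.** Let $B$ be any ball and $B'$ the concentric unit ball. Since $E\subset E_t$,
$$
|E\setminus B'|\le|E_t\setminus B|+(|B|-|B_1|)_+\le|E_t\triangle B|+(|E_t|-|B_1|)_+ .
$$
By Lemma 8, this gives $\mathcal A(E_t)\ge\mathcal A_*(E)-C_nt-o(1)$ for $t\in[0,1]$. Also $\mathcal A_*(E)\le|E|\le|B_1|$. Hence
$$
\int_0^1\mathcal A(E_t)^2dt\ge c_n\,\mathcal A_*(E)^3-o(1). \tag{6.4}
$$

**Step 4: the value at $t_1$.** Put $\rho=\rho(t_1)$ and let $x\in\Sigma_{t_1}$. By Lemma 8, $|x|\le\rho$ and
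$$
E_{t_1}\subset B_{|x|+2R_0}\subset B_{\rho+2R_0}\big(x-\rho x/|x|\big).
$$
The centre of the last ball is at distance $\rho$ from $x$. By inclusion and scaling, for every $\delta>0$,
$$
H_{k_{\delta\rho}}^{E_{t_1}}(x)\ge\rho^{-s}H_{k_\delta}^{B_{1+2R_0/\rho}}(e_1).
$$
Together with (6.2) and (5.3), this gives
$$
e^{st_1/d}U(t_1)\ge m\,\eta_\delta(t_1),\qquad \eta_\delta(t):=e^{st/d}\rho(t)^{-s}H_{k_\delta}^{B_{1+2R_0/\rho(t)}}(e_1). \tag{6.5}
$$
The function $\eta_\delta$ does not depend on $T$ or $\varepsilon$. By (2.1),
$$
\lim_{\delta\to0}\lim_{t\to\infty}\eta_\delta(t)=\lim_{\delta\to0}H^{B_1}_{k_\delta}(e_1)=h .
$$

**Step 5: passing to the limit.** Given $j\in\mathbb N$, choose $\delta$ and then $T\ge3$ so that $\eta_\delta(t)\ge h-1/j$ for all $t\ge T-2$. Then choose $\varepsilon$ small. Define $\phi_j=|X|$ on $\partial E_0$, and $\phi_j=0$ on the rest of $\partial E$.

Since $E\subset E_0$, we have $H_s^E\ge H_s^{E_0}$ on $\partial E_0$. By Lemma 8 and (6.3)–(6.5), for $\varepsilon$ small enough,
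$$
\Big|\int_{\partial E}\phi_j-\sigma\Big|\le\frac1j,\qquad \int_{\partial E}H_s^E\phi_j\ge U(0)\ge\sigma h+c\,\mathcal A_*(E)^3-\frac{\sigma+1}j .
$$
Here $c=c(n,s,\Lambda)$ does not depend on $j$. A weak-$*$ limit point of $(\phi_j)$ in $L^\infty(\partial E)$ has all the required properties. ∎

## 7. Completion of the proofs

### Theorem 3 for sets of class $C^{1,\gamma}$

Mollifying a $C^{1,\gamma}$ defining function of $E$ produces smooth sets $E_j$ whose boundaries are uniformly $C^{1,\gamma}$ and converge to $\partial E$ in $C^1$. Sliding along a fixed smooth vector field transversal to $\partial E$, we can write $E_j=\Psi_j(E)$, where the $\Psi_j$ are diffeomorphisms of $\mathbb R^n$ that tend to the identity in $C^1$.

The Lipschitz constants of $\Psi_j$ and $\Psi_j^{-1}$ tend to $1$, so $P_*(E_j)\to P_*(E)$. Since also $|E_j\triangle E|\to0$, we get $\mathcal A_*(E_j)\to\mathcal A_*(E)$. The convergence (2.1) is uniform in $j$, and hence $H_s^{E_j}\circ\Psi_j\to H_s^E$ uniformly on $\partial E$.

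Apply the smooth case to $E_j$, with $\Lambda+1$ in place of $\Lambda$, to obtain functions $\phi_j$. Any weak-$*$ limit point of $\phi_j\circ\Psi_j$ satisfies the conclusion for $E$.

### Theorem 3 for convex sets

Choose smooth convex sets $E_j\to E$ in the Hausdorff distance. Theorem 3 holds for them with $\phi=1$. Their perimeters and the quantities $\mathcal A_*(E_j)$ converge to those of $E$. It therefore suffices to show that $\int_{\partial E_j}H_s^{E_j}\to\int_{\partial E}H_s^E$.

For convex $E$ and $x\in\partial E$,
$$
H_s^E(x)=\int_{\mathbb R^n}\big(1-\chi_E(x+z)-\chi_E(x-z)\big)K(z)\,dz,
$$
and the integrand is nonnegative. By Fubini's theorem, $\mathcal H^d(\partial E\cap(\partial E+z))=0$ for almost every $z$. Integrating in $x$ therefore gives
$$
\int_{\partial E}H_s^E=\int_{\mathbb R^n}\big[P(E)-P(E\cap(E+z))\big]K(z)\,dz. \tag{7.1}
$$

We may assume that all $E_j$ contain a fixed ball $B_{r_0}$. Then $E_j\cap(E_j+z)\supset(1-|z|/r_0)E_j$ for $|z|<r_0$. So the bracket in (7.1) for $E_j$ lies between $0$ and $C\min(1,|z|)$. It converges to the bracket for $E$ whenever $z\notin\partial(E-E)$. Dominated convergence completes the proof of Theorem 3. ∎

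### Theorems 1 and 2

Take $\phi$ from Theorem 3. Since $0\le\phi\le1$ and $\int\phi=\sigma R^d$, Jensen's inequality gives
$$
\int_{\partial E}(H_s^E)_+^p\ \ge\int_{\partial E}(H_s^E)_+^p\,\phi\ \ge\ \sigma R^{d-sp}\Big(h+\frac c\sigma\,\mathcal A_*(E)^3\Big)^p .
$$
This proves (1.1), and balls give equality.

Conversely, suppose equality holds in (1.1). Then $\mathcal A_*(E)=0$. As $E$ is open, it lies in a ball $B$ of radius $R$. Thus
$$
P(B)=P_*(E)\le P(\operatorname{conv}E)\le P(B).
$$
Perimeter is strictly monotone on convex bodies, so $\operatorname{conv}\overline E=\overline B$. Every point of $\partial B$ is extreme, and hence $\partial B\subset\partial E$. For $x\in\partial B$,
$$
H_s^E(x)=hR^{-s}+2\int_{B\setminus E}K(x-y)\,dy .
$$
If $|B\setminus E|>0$, the integral of $(H_s^E)_+^p$ over $\partial B$ alone would exceed the right side of (1.1). Hence $|B\setminus E|=0$. An admissible set is the interior of its closure, so $E=B$.

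Items 1, 2 and 3 of Theorem 2 follow from $\sigma R^d\le P(E)$, from $|E|\le|B_R|$, and from $\sigma R^d=P(E)$, respectively. Theorem 1 is the case $p=d/s$. ∎

**Remark.** For $1\le p<d/s$, no positive constant makes (1.1) true with $P$ in place of $P_*$. To see this, remove from $B_1$ the closed balls of radius $\delta=\varrho^{1+1/(2d)}$ centred at the points of $\varrho\mathbb Z^n\cap B_{1/2}$, and let $\varrho\to0$. The perimeter grows like $\varrho^{-1/2}$. On the boundary of each hole, $H_s\le-h\delta^{-s}+C\varrho^{-s}<0$. On $\partial B_1$, the curvature $H_s$ stays bounded. So $\int(H_s)_+^p$ stays bounded while $P^{1-sp/d}\to\infty$.
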